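\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}
\title{Determination of a smooth heat conductor and its cavity among all bounded measurable conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Active thermography seeks the inner structure of a body from heat fluxes and temperatures on its surface. We study whether these data identify a smooth conductor when nothing is assumed about the competing conductors beyond uniform ellipticity. A competitor may have any bounded measurable anisotropic conductivity, any bounded measurable heat capacity, and Lipschitz cavities with Robin boundary condition. Unique continuation fails in this class. We prove, in every dimension $n\ge2$, that a competitor with the same Neumann-to-Dirichlet map on some time interval is a bi-Lipschitz deformation of the smooth conductor, under a geometric condition on the smooth conductor alone. The condition holds for every cavity-free conductor with strictly convex boundary and no closed geodesic, in particular for every non-trapping one, and for a homogeneous conductor with a convex Robin cavity. For isotropic conductors the coefficients, the cavity and the impedance coincide. The same results hold for the wave equation and for boundary spectral data. We also obtain a stability theorem that needs no a priori smoothness bound.
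\end{abstract}

\section{Introduction}

In active thermography one heats the surface of a specimen, records the surface temperature, and infers what lies inside. The outcome is usually a simple model, such as a smooth material with or without a cavity. Real specimens may be composites, porous or damaged, with structure on every scale. So it is natural to ask whether a smooth model that fits the data exactly must be the true one, or whether some very irregular body can imitate it.

We formulate the question as follows. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain and $D$ a possibly empty cavity in it. If a heat flux $f$ is applied during $(0,T)$, the temperature $u$ satisfies
\begin{equation}\label{eq:mp}
\left\{\begin{array}{ll}
\rho\,\partial_tu-\nabla\cdot(A\nabla u)=0&\textrm{in }(\Omega\setminus\overline D)\times(0,T),\\
A\nabla u\cdot\nu-\lambda u=0&\textrm{on }\partial D\times(0,T),\\
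A\nabla u\cdot\nu=f&\textrm{on }\partial\Omega\times(0,T),\\
u=0&\textrm{at }t=0,
\end{array}\right.
\end{equation}
where $\nu$ is the outer unit normal of $D$ or $\Omega$. The conductivity matrix $A(x)$ and the heat capacity $\rho(x)$ are only measurable, bounded and uniformly positive, and the impedance $\lambda(x)$ is bounded and non-negative. The data are the Neumann-to-Dirichlet map $\Lambda:f\mapsto u|_{\partial\Omega\times(0,T)}$. All of $D$, $A$, $\rho$ and $\lambda$ are unknown.

When the material around the anomaly is known, the problem is well understood. See \cite{EI} for uniqueness of inclusions, \cite{BDSV} for stability of Robin boundaries, and \cite{GNW} for a factorization method. Our starting point is the paper of Nakamura and Wang \cite{NW}, who reconstruct a Robin cavity by linear sampling when $A=I$ and $\rho=1$. For unknown but regular coefficients, the heat data determine the boundary spectral data \cite{CK,KKLM}, and one arrives at Gel'fand's inverse problem. This is solved by the boundary control method of Belishev and Kurylev \cite{Be,BK,KKL}, which rests on Tataru's unique continuation theorem \cite{Ta}. The regularity was lowered in \cite{AKKLT}, and recently by Honda and Lu \cite{HL}, whose results include Lipschitz metrics with a synthetic lower Ricci bound. Oksanen, Rakesh and Salo \cite{ORS} distinguish the Euclidean metric from all other smooth metrics by finitely many plane waves. All these results require regularity of both media that are compared. Below Lipschitz regularity the boundary control method loses its basis: unique continuation fails \cite{Mi}, and eigenfunctions can have compact support \cite{Fi}.

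For the stationary problem, bounded measurable conductivities are determined in the plane \cite{AP,ALP}. For $n\ge3$, uniqueness is known for scalar conductivities that are Lipschitz \cite{CR}, in $W^{1,n}$ (see \cite{CJLT} and its references), or, when $n=3$, H\"older with exponent above about $0.8146$ \cite{Hol}. It has also been announced for smooth Riemannian metrics \cite{OA1}. On the other hand, the preprint \cite{OA2} constructs two bounded measurable scalar conductivities in $\R^3$ with equal stationary data.

In this paper only one of the two conductors is smooth. Its coefficients define the Riemannian metric $g=\rho_0A_0^{-1}$. We prove that any conductor with the same map $\Lambda$ is obtained from it by a bi-Lipschitz change of variables fixing $\partial\Omega$, in each of the following cases:

(i) the smooth conductor has no cavity, its boundary is strictly convex for $g$, and it contains no closed geodesic;

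(ii) it carries a positive function, vanishing on the boundary of its cavity, whose level sets are strictly convex in at least one direction at each point;

(iii) its metric is Euclidean and its Robin cavity is convex.
\\These are special cases of one condition, the absence of what we call pockets; see Theorems \ref{th:geo} and \ref{th:main}. No smallness is assumed and conjugate points are allowed. In particular, no uniformly elliptic material can disguise a cavity as a smooth cavity-free body of this kind, in contrast with the degenerate cloaks of \cite{GLU}. We know of no earlier theorem that determines a general non-trapping medium among all bounded measurable ones in dimension $n\ge3$.

The proof uses unique continuation only in the smooth conductor. Equal data give an isometric embedding $U$ of the $L^2$ space of the smooth conductor into that of the rough one, which intertwines the two heat flows. It is not known in advance to be onto. There are three steps. First, propagation speeds from the two ends of a short geodesic, together with positivity of the heat flow, force $U$ to be a weighted composition operator near that geodesic. Second, the underlying point map is open and discrete, and a topological theorem shows that it is injective and stays away from the unknown cavity. Third, a curve shortening argument shows that such geodesics exhaust the body. Propagating information along short geodesics is familiar from the convex foliation method of Uhlmann and Vasy \cite{UV}. That intertwiners which preserve order or disjointness come from point maps is a theme of Arendt \cite{Ar}; here disjointness has to be derived from the boundary data.

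Section \ref{FP} treats the forward problem and the geometric condition. In Section \ref{IO} we construct $U$ and estimate its support. Section \ref{IP} contains the uniqueness theorem and its consequences, and Section \ref{con} discusses what remains open.

\section{The forward problem and the geometric condition}\label{FP}

In this section we define the data, state the inverse problem, and introduce the condition under which we solve it. All functions are real-valued.

A \emph{conductor} is a quadruple $\C=(D,A,\rho,\lambda)$. Here $D$ is an open set with Lipschitz boundary, possibly empty or disconnected, such that $\overline D\subset\Omega$ and $\Omega\setminus\overline D$ is connected. The symmetric matrix $A$ and the function $\rho$ are measurable on $\Omega\setminus\overline D$, and for some $\kappa\geq1$
\begin{equation}\label{eq:ell}
\kappa^{-1}I\le A\le\kappa I,\qquad\kappa^{-1}\le\rho\le\kappa .
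\end{equation}
Finally, $0\le\lambda\in L^\infty(\partial D)$. On $H^1(\Omega\setminus\overline D)$ we use the form
$$a(u,v):=\int_{\Omega\setminus\overline D}A\nabla u\cdot\nabla v\,dx+\int_{\partial D}\lambda uv\,d\sigma .$$
For $f\in L^2(\partial\Omega\times(0,T))$, the standard variational theory gives a unique weak solution $u\in L^2(0,T;H^1(\Omega\setminus\overline D))$ of \eqref{eq:mp}. We denote its trace on $\partial\Omega\times(0,T)$ by $\Lambda_\C f$. We shall only need fluxes $f\in L^2(\partial\Omega)$ that do not depend on time.

For $z>0$ and $f\in H^{-1/2}(\partial\Omega)$, let $N_\C(z)f\in H^{1/2}(\partial\Omega)$ be the trace of the solution $v$ of
\begin{equation}\label{eq:res}
a(v,\eta)+z\int_{\Omega\setminus\overline D}\rho v\eta\,dx=\langle f,\eta|_{\partial\Omega}\rangle,\qquad\eta\in H^1(\Omega\setminus\overline D).
\end{equation}

\begin{lemma}\label{lem:N}
If $\Lambda_\C f=\Lambda_{\C_0}f$ for all time-independent $f\in L^2(\partial\Omega)$, then $N_\C(z)=N_{\C_0}(z)$ for all $z>0$.
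\end{lemma}
{\bf Proof.} Let $(\mu_k,\varphi_k)$ be the eigenpairs of $a$, orthonormal in $L^2(\rho\,dx)$, and put $f_k=\int_{\partial\Omega}f\varphi_k\,d\sigma$. Then $\sum f_k^2/(1+\mu_k)\le C\|f\|^2$, and the solution of \eqref{eq:mp} is
$$u(t)=\sum_kf_k\varphi_k\int_0^te^{-\mu_ks}\,ds .$$
The series is holomorphic in $\mathrm{Re}\,t>0$ with values in $H^1$, and
\begin{equation}\label{eq:lap}
\|u(t)\|_{H^1}\le C(1+t)\|f\|\quad(t>0),\qquad z\int_0^\infty e^{-zt}u(t)|_{\partial\Omega}\,dt=N_\C(z)f .
\end{equation}
By analyticity the two boundary temperatures agree for all $t>0$. The claim follows since $L^2(\partial\Omega)$ is dense in $H^{-1/2}(\partial\Omega)$. \hfill$\Box$

\bigskip
We call $\C$ \emph{equivalent} to $\C_0=(D_0,A_0,\rho_0,\lambda_0)$ if there is a bi-Lipschitz homeomorphism $F:\overline\Omega\setminus D\to\overline\Omega\setminus D_0$, equal to the identity on $\partial\Omega$ and mapping $\partial D$ onto $\partial D_0$, such that
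\begin{equation}\label{eq:push}
A_0\circ F=\frac{F'A\,(F')^T}{|\det F'|},\qquad\rho_0\circ F=\frac{\rho}{|\det F'|}\qquad\textrm{a.e.},
\end{equation}
and $F$ carries the measure $\lambda\,d\sigma$ to $\lambda_0\,d\sigma$. Here $F'$ is the Jacobian matrix. A change of variables shows that equivalent conductors have the same data. We call $\C_0$ \emph{smooth} if $A_0$ and $\rho_0$ extend to positive $C^\infty$ coefficients on $\R^n$. We fix such an extension, with $A_0=I$ and $\rho_0=1$ outside a large ball. No further regularity of $D_0$ or $\lambda_0$ is required.

\bigskip
{\bf Inverse Problem:} Let $\C_0$ be smooth and $\C$ arbitrary. Does $\Lambda_\C=\Lambda_{\C_0}$ imply that $\C$ is equivalent to $\C_0$?

\bigskip
Let $d_g$ and $B_g(p,r)$ be the distance and the open balls of the metric $g=\rho_0A_0^{-1}$ on $\R^n$. Fix a positive lower bound $\iota_0$ for its injectivity radius. Put
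$$X_0:=\R^n\setminus\overline{D_0},\qquad\iota(p):=\min\{\iota_0,\,d_g(p,D_0)\},$$
with $\iota=\iota_0$ if $D_0=\emptyset$. A \emph{chord} is a geodesic segment that starts at a point $p\in X_0$ and has length less than $\iota(p)/3$. A \emph{pocket} of $\C_0$ is a non-empty set $P\subset\overline\Omega\setminus\overline{D_0}$, closed in $X_0$, that meets no chord with both endpoints outside $P$. Thus the complement of a pocket is locally convex. One may think of the part of a body behind a bottleneck, or of a dent in a cavity.

\begin{theorem}\label{th:geo}
A smooth conductor has no pocket in each of the following cases.

{\rm(a)} $D_0=\emptyset$, and $\Omega$ is contained in a bounded domain $B$ (possibly $B=\Omega$) with smooth strictly $g$-convex boundary such that $\overline B$ contains no closed geodesic.

{\rm(b)} There is $\phi\in C(\overline{X_0})\cap C^2(X_0)$, positive in $X_0$ and zero on $\partial D_0$, such that at each point of $\overline\Omega\setminus\overline{D_0}$ some vector $v$ satisfies $d\phi(v)=0$ and $\mathrm{Hess}_g\phi\,(v,v)>0$.

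{\rm(c)} The metric $g$ is Euclidean and $D_0$ is non-empty and convex. More generally, if $g$ is Euclidean and $D_0\ne\emptyset$, every pocket lies in the closed convex hull of $D_0$.
\end{theorem}
{\bf Proof.} Suppose that $P$ is a pocket. In case (b), $\phi$ attains its maximum over $P$ at a point $y\in P$. Along the geodesic through $y$ with direction $v$, the function $\phi$ has a strict local minimum at $y$. A short piece of this geodesic is a chord through $y$ with endpoints outside $P$, a contradiction.

In case (c), suppose that some point of $P$ is outside the closed convex hull. Take a closed ball, with center $c$, that contains $\overline{D_0}$ but not this point. Then $|y-c|$ attains its maximum over $P$ at a point of $P$. A short segment through this point, tangent to the sphere about $c$, gives the same contradiction.

For (a) we adapt the curve shortening argument of Birkhoff and Lyusternik--Fet; see \cite{Kl}. The parallel hypersurfaces near $\partial B$ are strictly convex. So the signed distance to $\partial B$, taken positive outside $B$, has no local maximum near $\partial B$ along any geodesic. This has two consequences. First, we may enlarge $B$ by a thin collar and assume $\overline\Omega\subset B$. Second, there is $\epsilon\in(0,\iota_0/30)$ such that the minimizing geodesic between two points of $B$ at distance at most $10\epsilon$ lies in $B$, and likewise for $\overline B$. The open set $Y:=B\setminus P$ then has the same property. Hence two continuous maps into $Y$ at uniform distance at most $10\epsilon$ are homotopic in $Y$.

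We claim that every continuous map $\alpha:S^m\to Y$, $m\ge1$, is null-homotopic. Parametrize $S^m$ by $(z,\theta)\mapsto(z,\sqrt{1-|z|^2}\,e^{i\theta})$, with $z$ in the closed unit ball of $\R^{m-1}$. Thus $\alpha$ is a family of loops, which are constant for $|z|=1$. Choose $k$ so that each $\theta$-interval of length $2\pi/k$ is mapped to a set of diameter at most $\epsilon$.

Let $\mathcal Z$ be the compact space of cyclic $k$-tuples $\xi=(\xi_i)$ in $\overline B$ with $\ell_i:=d_g(\xi_i,\xi_{i+1})\le\epsilon$, and put $e(\xi)=\sum\ell_i^2$. Let $M\xi$ be the tuple of midpoints of the sides of the geodesic polygon $\xi$. Its sides have length at most $(\ell_i+\ell_{i+1})/2$. So $M$ maps $\mathcal Z$ continuously into itself, and $e(M\xi)\le e(\xi)$. If equality holds, then all $\ell_i$ are equal, and the polygon is either a point or has no corners. As there is no closed geodesic, $e(M\xi)<e(\xi)$ whenever $e(\xi)>0$. By compactness, $e\circ M^j\to0$ uniformly on $\mathcal Z$.

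Let $\xi(z)=(\alpha(z,2\pi i/k))_i$, and let $\alpha_j(z,\cdot)$ be the polygon with vertices $M^j\xi(z)$, each side being traversed at constant speed in time $2\pi/k$. Each $\alpha_j$ is a continuous map $S^m\to Y$. Consecutive members of the sequence $\alpha,\alpha_0,\alpha_1,\dots$ are at distance at most $3\epsilon$, hence homotopic. For large $j$, the map $\alpha_j$ is within $\epsilon$ of $(z,\theta)\mapsto\alpha_j(z,0)$, which factors through a ball. This proves the claim.

By the Hurewicz theorem, applied to each component, $H_{n-1}(Y)=0$. By Alexander duality, the complement of $Y$ in $S^n=\R^n\cup\{\infty\}$ is connected. But this complement is the disjoint union of the non-empty compact sets $P$ and $S^n\setminus B$. This contradiction completes the proof. \hfill$\Box$

\bigskip
For $n\ge3$, condition (b) asks for much less than a convex foliation. It holds for a foliation by strictly mean convex hypersurfaces. It also holds for a homogeneous body with a smooth, strictly star-shaped cavity that has at least one positive principal curvature at each point, such as a dumbbell. For the latter, take for $\phi$ the Minkowski functional of the cavity minus one.

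\section{The intertwining operator and its support}\label{IO}

In this section and the next, $\C_0$ is smooth, $\C$ is arbitrary, and
\begin{equation}\label{eq:data}
N_\C(z)=N_{\C_0}(z)\qquad\textrm{for all }z>0 .
\end{equation}
Put $E:=\R^n\setminus\overline\Omega$ and $X:=\R^n\setminus\overline D$, and extend $(A,\rho)$ to $E$ by $(A_0,\rho_0)$. Let $L\ge0$ be the self-adjoint operator in $H:=L^2(X,\rho\,dx)$ defined by the form
$$\E(u,v):=\int_XA\nabla u\cdot\nabla v\,dx+\int_{\partial D}\lambda uv\,d\sigma,\qquad u,v\in H^1(X).$$
The operators $R_\tau:=\tau^2(L+\tau^2)^{-1}$, $\tau>0$, preserve positivity by the weak maximum principle. Define $H_0$, $\E_0$, $L_0$ and $R^0_\tau$ in the same way on $X_0$. We also write $L_0$ for the differential expression $-\rho_0^{-1}\nabla\cdot A_0\nabla$. Inner products are denoted by $\langle\cdot,\cdot\rangle$, and functions on subsets are extended by zero.

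\begin{lemma}\label{lem:U}
There is a linear isometry $U:H_0\to H$ such that $Uf=f$ for $f\in L^2(E)$ and $U\Phi(L_0)=\Phi(L)U$ for all bounded Borel functions $\Phi$. Consequently $U$ maps the domain of $L_0$ into that of $L$, with $LU=UL_0$ there, and it maps $H^1(X_0)$ into $H^1(X)$, with $\E(Uu,Uv)=\E_0(u,v)$.
\end{lemma}
{\bf Proof.} Let $f\in L^2(E)$ and $v_0=(L_0+z)^{-1}f$. In $\Omega\setminus\overline{D_0}$ the function $v_0$ solves \eqref{eq:res} for $\C_0$, with some flux in $H^{-1/2}(\partial\Omega)$. Let $v$ be the solution for $\C$ with the same flux. By \eqref{eq:data} the traces of $v$ and $v_0$ on $\partial\Omega$ agree. Hence the function equal to $v$ in $\Omega\setminus\overline D$ and to $v_0$ in $E$ is $(L+z)^{-1}f$. By uniqueness for the Stieltjes transform,
$$\langle\Phi(L)f,f'\rangle=\langle\Phi(L_0)f,f'\rangle,\qquad f,f'\in L^2(E),$$
for all bounded Borel $\Phi$. Therefore $\sum\Phi_j(L_0)f_j\mapsto\sum\Phi_j(L)f_j$, for finite sums with $f_j\in L^2(E)$, is a well-defined isometry with the intertwining property.

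It remains to show that these sums are dense in $H_0$. If $\psi$ is orthogonal to them, then $w(t)=e^{-t\sqrt{L_0}}\psi$ vanishes on $(0,\infty)\times E$. It solves the smooth elliptic equation $\partial_t^2w-L_0w=0$ in the connected set $(0,\infty)\times X_0$. By unique continuation $w=0$, so $\psi=0$. \hfill$\Box$

\bigskip
We next need a distance on the rough conductor. Since $X$ is connected with compact Lipschitz boundary, a function with bounded weak gradient on $X$ is Lipschitz on $\overline X$, with constant at most $C\|\nabla\phi\|_\infty$. Let $\mathcal P$ be the set of such functions with $A\nabla\phi\cdot\nabla\phi\le\rho$ a.e., and put
$$d(x,x'):=\sup_{\phi\in\mathcal P}\,\big(\phi(x)-\phi(x')\big),\qquad x,x'\in\overline X .$$
This is a metric comparable to the Euclidean one. For $\C_0$, the corresponding class contains the functions $d_g(p,\cdot)$, and the corresponding distance between two points is at most the $g$-length of any curve joining them in $X_0$.

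The following lemma holds for every conductor, in particular for $\C_0$. Part (a) is finite speed of propagation. Part (b) is a form of Varadhan's lower bound, known for rough coefficients from Norris \cite{No} and Hino and Ram\'irez \cite{HR}. We include a proof, following the idea of \cite{HR}, because of the Robin term.

\begin{lemma}\label{lem:speed}
Let $f,f'\in H$.

{\rm(a)} If $\phi\in\mathcal P$ and $f=0$ on $\{\phi>s\}$, then $\cos(t\sqrt L)f=0$ on $\{\phi>s+|t|\}$. If moreover $f'=0$ on $\{\phi<s+b\}$ with $b\ge0$, then $|\langle R_\tau f,f'\rangle|\le e^{-\tau b}\|f\|\,\|f'\|$.

{\rm(b)} If $f,f'$ are non-negative, non-zero and supported in compact sets $S,S'\subset\overline X$, and $b>\max_{S\times S'}d$, then $e^{\tau b}\langle R_\tau f,f'\rangle\to+\infty$ as $\tau\to\infty$.
\end{lemma}
{\bf Proof.} (a) Let first $f\in H^1(X)$ be arbitrary, and let $v$ solve $v_{tt}+Lv=0$ with $v(0)=0$ and $v_t(0)=f$. For bounded $\chi\in\mathcal P$ and $k>0$, the energy
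$$e(t)=\int_Xe^{2k\chi}\big(\rho v_t^2+A\nabla v\cdot\nabla v\big)dx+\int_{\partial D}e^{2k\chi}\lambda v^2d\sigma$$
satisfies $|e'|=4k\,|\int_Xe^{2k\chi}v_t\,A\nabla v\cdot\nabla\chi\,dx|\le2ke$. Hence $\|e^{k\chi}\cos(t\sqrt L)f\|\le e^{k|t|}\|e^{k\chi}f\|$, and by density this holds for all $f\in H$. For fixed $t$, take $\chi=\min\{(\phi-s)_+,|t|+1\}$ and let $k\to\infty$. This gives the first assertion. The second follows from $R_\tau=\tau\int_0^\infty e^{-\tau t}\cos(t\sqrt L)\,dt$.

(b) Put $u_\tau=R_\tau f\ge0$ and $w_\tau=-\tau^{-1}\log(u_\tau+e^{-\tau b})$. For $\eta\in C_c^\infty(\R^n)$, we test the inequality $(L+\tau^2)u_\tau\ge0$ with $\eta^2/(u_\tau+e^{-\tau b})$ and obtain
$$\int_X\eta^2A\nabla w_\tau\cdot\nabla w_\tau\,dx\le\int_X\rho\eta^2dx-\frac2\tau\int_X\eta\,A\nabla w_\tau\cdot\nabla\eta\,dx+\frac1{\tau^2}\int_{\partial D}\lambda\eta^2d\sigma .$$
Therefore
\begin{equation}\label{eq:log}
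\limsup_{\tau\to\infty}\int_X\eta^2A\nabla w_\tau\cdot\nabla w_\tau\,dx\le\int_X\rho\eta^2dx .
\end{equation}
Take any sequence $\tau\to\infty$. Since $u_\tau\to f$ in $H$, along a subsequence $w_\tau\to0$ a.e.\ on $\{f>0\}$, and uniformly on a subset of positive measure. By \eqref{eq:log} and the Poincar\'e inequality, a further subsequence converges to some $w$, a.e.\ and weakly in $H^1$ on bounded parts of $X$. By \eqref{eq:log} and lower semicontinuity, $w\in\mathcal P$. As $w$ vanishes at a point of $S$, we have $w<b$ on $S'$. So $e^{\tau b}u_\tau=e^{\tau(b-w_\tau)}-1\to\infty$ a.e.\ on $S'$. Fatou's lemma gives the assertion along this subsequence, which suffices. \hfill$\Box$

\bigskip
We say that an open set $V\subset X_0$ is \emph{matched} if there is a locally bi-Lipschitz homeomorphism $G$ of $V$ onto an open subset of $X$ such that, for all $f\in L^2(V)$,
\begin{equation}\label{eq:match}
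Uf=f\circ G^{-1}\ \textrm{ on }G(V),\qquad Uf=0\ \textrm{ elsewhere}.
\end{equation}
The point $G(y)$ is the intersection of the supports of $U1_{B_g(y,\delta)}$ over all small $\delta$. So the maps belonging to two matched sets agree on the overlap. Disjoint matched sets have disjoint images, because $U$ preserves orthogonality. It follows that the union $O$ of all matched sets is matched. From now on $G$ denotes its map. By Lemma \ref{lem:U}, $E\subset O$ and $G$ is the identity on $E$.

\begin{lemma}\label{lem:supp}
Let $p,q\in O$.

{\rm(a)} If $r<\iota(p)$ and $f\in L^2(B_g(p,r))$, then $d(G(p),x)\le r$ for all $x\in\supp Uf$.

{\rm(b)} $d(G(p),G(q))\ge d_g(p,q)$.
\end{lemma}
{\bf Proof.} (a) We use Tataru's theorem \cite{Ta} in its global form (see \cite{KKL}): a distribution solution of the smooth equation $w_{tt}+L_0w=0$ in $(-r,r)\times B_g(p,r)$ that vanishes on $(-r,r)\times B_g(p,\delta)$ for some $\delta>0$ vanishes wherever $|t|+d_g(p,y)<r$. Apply it to $w=\cos(t\sqrt{L_0})\psi$, where $\psi$ is orthogonal to all the functions
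\begin{equation}\label{eq:waves}
\cos(t\sqrt{L_0})f',\qquad|t|<r,\quad f'\in L^2(B_g(p,\delta)).
\end{equation}
We find that $\psi=0$ on $B_g(p,r)$. So $f$ lies in the closed span of the functions \eqref{eq:waves}, whose images under $U$ are $\cos(t\sqrt L)Uf'$. For small $\delta$, \eqref{eq:match} shows that $Uf'$ is supported in $\{d(G(p),\cdot)\le\delta'\}$, where $\delta'\to0$ as $\delta\to0$. By Lemma \ref{lem:speed}(a), $\supp Uf\subset\{\phi\le\phi(G(p))+\delta'+r\}$ for each $\phi\in\mathcal P$. Now let $\delta\to0$.

(b) We may assume $p\ne q$. Let $f,f'$ be the indicator functions of $B_g(p,\delta)$ and $B_g(q,\delta)$. Lemma \ref{lem:speed}(a) for $\C_0$ gives
$$\langle R_\tau Uf,Uf'\rangle=\langle R^0_\tau f,f'\rangle\le Ce^{-\tau(d_g(p,q)-2\delta)} .$$
The functions $Uf$ and $Uf'$ are the indicator functions of small neighborhoods of $G(p)$ and $G(q)$. Lemma \ref{lem:speed}(b) therefore gives $d_g(p,q)-2\delta\le d(G(p),G(q))+o(1)$ as $\delta\to0$. \hfill$\Box$

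\section{Uniqueness for the inverse problem}\label{IP}

In this section we show that the complement of $O$ is empty or a pocket. We begin with the point maps that will arise.

Let $W\subset\overline X$ be relatively open and $V\subset X_0$ open. Let $\tilde A,\tilde\rho$ be measurable coefficients on $W$ that satisfy bounds of the form \eqref{eq:ell} locally. A locally Lipschitz map $F:W\to V$ is called a \emph{morphism} for $(\tilde A,\tilde\rho)$ if
\begin{equation}\label{eq:mor}
\int_W\tilde A\nabla(f\circ F)\cdot\nabla\eta\,dx=\int_W\tilde\rho\,\big((L_0f)\circ F\big)\,\eta\,dx
\end{equation}
for all $f\in C_c^\infty(V)$ and all Lipschitz $\eta$ with compact support in $W$. The support of $\eta$ may meet $\partial D$. Clearly \eqref{eq:mor} then holds for every $f$ that is smooth near $F(\supp\eta)$.

A map is \emph{discrete} if its fibers are discrete. Its \emph{branch set} is the set where it is not a local homeomorphism. We use the theorem of \v Cernavski\u\i\ and V\"ais\"al\"a \cite{Va1}; see also \cite[Chapter I, \S4]{Ri}.

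\medskip\noindent
{\bf (CV)} \emph{The branch set of a continuous, open and discrete map from a domain in $\R^n$ to $\R^n$ has topological dimension at most $n-2$. The local degree of the map is non-zero and has the same sign at all points.}

\begin{lemma}\label{lem:mor}
Let $F:W\to V$ be a morphism. Then $W\cap\partial D=\emptyset$, the map $F$ is open and discrete, and
\begin{equation}\label{eq:conf}
F'\tilde A\,(F')^T=\tilde\rho\;g^{-1}\circ F\qquad\textrm{a.e.}
\end{equation}
If $F$ is injective, it is locally bi-Lipschitz.
\end{lemma}
{\bf Proof.} Apply \eqref{eq:mor} to the pairs $(f,\eta)=(y_iy_j,\eta)$, $(y_i,F_j\eta)$ and $(y_j,F_i\eta)$. Since $L_0(y_iy_j)=y_iL_0y_j+y_jL_0y_i-2g^{ij}$, subtraction gives \eqref{eq:conf}. In particular $F$ is not constant on any ball.

We first prove that a locally Lipschitz map satisfying \eqref{eq:mor} on an open subset of $\R^n$ is open and discrete. Fix a point $x_0$ and put $y_0=F(x_0)$. Take a ball $V'\Subset V$ about $y_0$, and let $K(y,y')$ be the Dirichlet Green function of $L_0$ in $V'$. Let $B$ be any small ball about $x_0$ with $F(\overline B)\subset V'$, and choose $x_1\in B$ with $F(x_1)\ne y_0$.

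Openness follows as for harmonic morphisms \cite{Fu}. Suppose that $y_k\to y_0$ with $y_k\notin F(B)$. Then the functions $K(F(\cdot),y_k)$ are positive solutions of $\nabla\cdot\tilde A\nabla v=0$ in $B$. They tend to infinity at $x_0$ and stay bounded at $x_1$. This contradicts Moser's Harnack inequality \cite[Theorem 8.20]{GT}. So $F(B)$ is a neighborhood of $y_0$.

For discreteness, let $0\le\chi_r\le1$ be smooth, equal to $1$ for $|y-y_0|\le r$ and to $0$ for $|y-y_0|\ge2r$. Let $v_r\ge0$ solve $L_0v_r=\chi_r$ in $V'$ with zero boundary values. Since $F(x_1)\neq y_0$, we have $v_r(F(x_1))\le Cr^n$ for small $r$. By \eqref{eq:mor}, $-\nabla\cdot\tilde A\nabla(v_r\circ F)=\tilde\rho\,\chi_r\circ F$ in $B$. The Dirichlet Green function of $-\nabla\cdot\tilde A\nabla$ in $B$ with pole $x_1$ (see \cite{LSW}) has a positive lower bound on the concentric ball $\frac12B$, by the Harnack inequality. The maximum principle therefore gives
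$$\big|\{x\in\tfrac12B:\ |F(x)-y_0|\le r\}\big|\le C\,v_r(F(x_1))\le Cr^n .$$
As $F$ is Lipschitz on $B$, there is $c>0$ such that, for any $m$ points of $F^{-1}(y_0)\cap\frac12B$ and small $r$, the set on the left contains $m$ disjoint balls of radius $cr$. Hence $m$ is bounded, and $F$ is discrete.

Now suppose that $x_0\in W\cap\partial D$. Map a neighborhood of $x_0$ in $\overline X$ onto a half ball by a bi-Lipschitz chart, and transform the coefficients as in \eqref{eq:push}. Extend $F$ and $\tilde\rho$ evenly across $\{x_n=0\}$, and extend $\tilde A$ by $J\tilde A(Jx)J$, where $J$ is the reflection. The test functions in \eqref{eq:mor} need not vanish on $\partial D$, so adding the two halves gives \eqref{eq:mor} on the full ball. The extended map is therefore open and discrete. Being even, it is not locally injective at any point of $\{x_n=0\}$. This contradicts (CV).

Finally, by \eqref{eq:conf} the singular values of $F'$ are locally bounded above and below. If $F$ is injective, it is therefore locally quasiconformal, and so is its inverse \cite{Va2}. The inverse then belongs to $W^{1,n}_{\rm loc}$ and has locally bounded derivative, so it is locally Lipschitz. \hfill$\Box$

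\bigskip
The next lemma is the main step.

\begin{lemma}\label{lem:chord}
Every chord with both endpoints in $O$ is contained in $O$.
\end{lemma}
{\bf Proof.} Otherwise a chord from $p\in O$ to $q\in O$ contains a point $y_0\in\partial O$. We shall show that a neighborhood of $y_0$ is matched, which is a contradiction.

The function $\iota$ is $1$-Lipschitz, so along the chord it exceeds twice the length of the chord. Choose linearly independent $g$-unit vectors $v_1,\dots,v_n$ at $y_0$, close to the direction of the chord, and put
$$p_i:=\exp_{y_0}\!\big(-d_g(p,y_0)\,v_i\big),\qquad r_i(y):=d_g(p_i,y),\qquad q_i(y):=\exp_y\!\big(d_g(y_0,q)\,\nabla_gr_i(y)\big).$$
Then $p_i\in O$ and $\nabla_gr_i(y_0)=v_i$. Hence there is a small ball $V\Subset X_0\setminus\{p_1,\dots,p_n\}$ about $y_0$ with the following properties. The map $\mathbf r=(r_1,\dots,r_n)$ is a diffeomorphism of $V$ onto an open set. For $y\in\overline V$ we have $q_i(y)\in O$, $r_i(y)<\iota(p_i)$, $d_g(y,q_i(y))<\iota(q_i(y))$, and
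\begin{equation}\label{eq:add}
d_g(p_i,q_i(y))=r_i(y)+d_g(y,q_i(y)).
\end{equation}
Note that $V\cap O\ne\emptyset$. On $\overline X$ we define $s_i(x):=d(G(p_i),x)$ and $\mathbf s=(s_1,\dots,s_n)$, and we put
$$W:=\mathbf s^{-1}(\mathbf r(V)),\qquad F:=\mathbf r^{-1}\circ\mathbf s:\ W\to V .$$
The set $W$ is relatively open in $\overline X$, and $F$ is locally Lipschitz and proper.

\medskip
\emph{Step 1: $U$ is a weighted composition operator on $V$.} Let $y\in V$, let $f\in L^2(B_g(y,\delta))$ with $\delta$ small, and let $x\in\supp Uf$. Lemma \ref{lem:supp}(a), applied at $p_i$ and at $q_i=q_i(y)$, gives
$$s_i(x)\le r_i(y)+\delta,\qquad d(G(q_i),x)\le d_g(y,q_i)+\delta .$$
By the triangle inequality, Lemma \ref{lem:supp}(b) and \eqref{eq:add},
$$s_i(x)\ge d(G(p_i),G(q_i))-d(G(q_i),x)\ge r_i(y)-\delta .$$
Thus $|s_i(x)-r_i(y)|\le\delta$ for all $i$.

If $f$ is supported in a compact set $Z\subset V$, we split it into finitely many such pieces with centers in $Z$ and let $\delta\to0$. This gives $\supp Uf\subset F^{-1}(Z)$. By inner regularity, $U1_Z$ vanishes a.e.\ outside $F^{-1}(Z)$ for every Borel set $Z\subset V$. Put $h:=U1_V$. The two terms in $h=U1_Z+U1_{V\setminus Z}$ live on disjoint sets, so $U1_Z=h\cdot(1_Z\circ F)$. By linearity and uniform approximation,
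\begin{equation}\label{eq:comp}
Uf=h\cdot(f\circ F)\ \textrm{ on }W,\qquad Uf=0\ \textrm{ elsewhere},
\end{equation}
for every bounded Borel function $f$ on $V$.

\medskip
\emph{Step 2: the equation for $h$.} For $f\in C_c^\infty(V)$, Lemma \ref{lem:U} and \eqref{eq:comp} give
\begin{equation}\label{eq:int}
L\big(h\cdot(f\circ F)\big)=h\cdot\big((L_0f)\circ F\big).
\end{equation}
Taking $f=1$ near a given compact subset of $V$, we see that $h$ is locally in $H^1$ on $W$, and that $\E(h,\eta)=0$ for all $\eta\in H^1(X)$ with compact support in $W$. By the De Giorgi--Nash--Moser theory \cite[Theorems 8.20 and 8.22]{GT}, $h$ is continuous on $W$, and it satisfies the Harnack inequality on open subsets where it is non-negative.

These facts hold at points of $W\cap\partial D$ as well. Indeed, after flattening the boundary, the Robin term becomes
$$\int_{x_n=0}\hat\lambda(x')\,h\eta\,dx'=-\int_{x_n>0}\hat\lambda(x')\,\partial_n(h\eta)\,dx$$
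with bounded $\hat\lambda$. So the even extension of $h$ solves a divergence form equation with bounded lower order coefficients, to which the cited theorems apply.

\medskip
\emph{Step 3: $h\ge0$.} Suppose that $h(x_1)<0$. Put $y_1=F(x_1)$ and $r=r_1(y_1)$. Choose $p'\in O$ in the interior of the minimizing geodesic from $p_1$ to $y_1$, and put $\ell=d_g(p',y_1)$. If $d_g(p_1,y)\ge r$ and $d_g(p',y)\le\ell$, then the broken geodesic from $p_1$ through $p'$ to $y$ is minimizing and has length $r$. It has no corner, so $y=y_1\in V$. By compactness, for all small $\epsilon>0$,
\begin{equation}\label{eq:gap}
y\notin V\ \textrm{ and }\ d_g(p_1,y)\ge r-\epsilon\quad\Longrightarrow\quad d_g(p',y)>\ell+5\epsilon .
\end{equation}
Fix such an $\epsilon$ with $B_g(p',\epsilon)\Subset O$ and $B_g(y_1,\epsilon)\Subset V$. Let $Q\subset W$ be a neighborhood of $x_1$ such that $h<0$ on $Q$ and $F(Q)\subset B_g(y_1,\epsilon)$. Put $\psi=U^*1_Q$.

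Since $s_1>r-\epsilon$ on $Q$, Lemma \ref{lem:supp}(a) shows that $\psi=0$ on $B_g(p_1,r-\epsilon)$. By \eqref{eq:gap}, $\psi1_{X_0\setminus V}$ vanishes on $B_g(p',\ell+5\epsilon)$. For Borel sets $Z\subset V$, \eqref{eq:comp} gives
$$\int_Z\rho_0\psi\,dy=\int_{Q\cap F^{-1}(Z)}\rho h\,dx .$$
So $\psi1_V$ is non-positive, non-zero, and vanishes outside $B_g(y_1,\epsilon)$. Let $f$ be the indicator function of $B_g(p',\epsilon)$. Then $Uf\ge0$ by \eqref{eq:match}, and hence
$$0\le\langle R_\tau Uf,1_Q\rangle=\langle R_\tau^0f,\psi1_V\rangle+\langle R^0_\tau f,\psi1_{X_0\setminus V}\rangle .$$
Multiply by $e^{\tau(\ell+3\epsilon)}$ and apply Lemma \ref{lem:speed} to $\C_0$. The first term on the right tends to $-\infty$ by part (b). The second is $O(e^{-\tau\epsilon})$ by part (a). This contradiction proves $h\ge0$.

\medskip
\emph{Step 4: $F$ is a homeomorphism of $W_+:=\{h>0\}$ onto $V$.} The set $W_+$ is non-empty because $U$ is an isometry. By the Harnack inequality it is a union of components of $W$. So $F$ is proper on each component of $W_+$.

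Let $f\in C_c^\infty(V)$, write $\tilde f=f\circ F$, and let $\eta$ be Lipschitz with compact support in $W_+$. The product rule gives
$$\E(h\tilde f,h\eta)-\E(h,h\tilde f\eta)=\int_{W_+}h^2A\nabla\tilde f\cdot\nabla\eta\,dx,$$
since the Robin terms cancel. The second term on the left vanishes by Step 2, and the first is given by \eqref{eq:int}. Hence $F|_{W_+}$ is a morphism for $(h^2A,h^2\rho)$. By Lemma \ref{lem:mor}, $W_+\subset X$, and $F$ is open and discrete on $W_+$. The image of each component of $W_+$ is open and closed in $V$, so it equals $V$.

Let $x\in W_+$ with $y=F(x)\in V\cap O$. Compare \eqref{eq:match} and \eqref{eq:comp} for continuous functions $f\geq0$ with $f(y)>0$ and support shrinking to $y$. We obtain
\begin{equation}\label{eq:one}
x=G(y),\qquad h(x)=1 .
\end{equation}
So the fibers of $F|_{W_+}$ over the non-empty open set $V\cap O$ are single points. Consequently $W_+$ is connected, and the proper map $F:W_+\to V$ has degree $\pm1$. The degree is the sum of the local degrees over any fiber. By (CV), every fiber is a single point. Thus $F:W_+\to V$ is a homeomorphism, and it is locally bi-Lipschitz by Lemma \ref{lem:mor}. Denote its inverse by $G_V$.

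\medskip
\emph{Step 5: $h=1$ on $W_+$.} Put $k=(1/h)\circ G_V\in H^1_{\rm loc}(V)$. Given $\eta\in C_c^\infty(V)$, choose $\chi\in C_c^\infty(W_+)$ equal to $1$ near $G_V(\supp\eta)$. By \eqref{eq:comp}, the function $f=k\cdot(\chi\circ G_V)\in H^1(X_0)$ satisfies $Uf=\chi$. Therefore
$$\int_VA_0\nabla k\cdot\nabla\eta\,dy=\E_0(f,\eta)=\E(\chi,U\eta)=0 .$$
So $k$ solves a smooth elliptic equation in $V$, and $k=1$ on $V\cap O$ by \eqref{eq:one}. Unique continuation gives $k=1$ in $V$. Now \eqref{eq:comp} says that $V$ is matched. The proof is complete. \hfill$\Box$

\bigskip
We can now state and prove the main result.

\begin{theorem}\label{th:main}
Let $n\ge2$ and $T>0$. Let $\C_0=(D_0,A_0,\rho_0,\lambda_0)$ be a smooth conductor without pockets, for instance one of those in Theorem \ref{th:geo}. Let $\C=(D,A,\rho,\lambda)$ be any conductor with bounded measurable coefficients. If
$$\Lambda_\C f=\Lambda_{\C_0}f\quad\textrm{on }\partial\Omega\times(0,T)$$
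for all time-independent $f\in L^2(\partial\Omega)$, then $\C$ is equivalent to $\C_0$. If in addition $A$ and $A_0$ are scalar, then $D=D_0$, and $A=A_0$, $\rho=\rho_0$, $\lambda=\lambda_0$ almost everywhere.
\end{theorem}
{\bf Proof.} By Lemma \ref{lem:N}, \eqref{eq:data} holds. By Lemma \ref{lem:chord}, the set $X_0\setminus O$ is empty or a pocket. Hence $O=X_0$.

Put $F=G^{-1}$ on $G(O)$. Since $U$ is an isometry, \eqref{eq:match} gives the second identity in \eqref{eq:push} on $G(O)$. Since $LU=UL_0$, the map $F$ is a morphism for $(A,\rho)$, and \eqref{eq:conf} gives the first identity. It also shows that $F'$ and $G'$ are bounded.

The range of $U$ is $L^2(G(O))$, and it is invariant under $R_\tau$. By Lemma \ref{lem:speed}(b), this is possible only if $X\setminus G(O)$ has measure zero. For $\chi\in C_c^\infty(\R^n)$ we have $(\chi y_i)\circ F=U(\chi y_i)\in H^1(X)$. Take $\chi=1$ on a large ball and recall that $F$ is the identity on $E$. We see that $F$ has a bounded weak derivative on all of $X$. Hence $F$ extends to a Lipschitz map $\overline X\to\overline{X_0}$. Likewise $G$ extends to a Lipschitz map $\overline{X_0}\to\overline X$. The extensions are inverse to each other, because this is true on dense subsets. They equal the identity on $\overline E$, and $F(\partial D)=\partial D_0$ by invariance of domain.

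For $u,v\in C_c^\infty(\R^n)$ we have $\E(u\circ F,v\circ F)=\E_0(u,v)$. The volume integrals agree by \eqref{eq:push}, so the boundary integrals agree too. Thus $F$ carries $\lambda\,d\sigma$ to $\lambda_0\,d\sigma$, and $\C$ is equivalent to $\C_0$.

If $A$ and $A_0$ are scalar, \eqref{eq:push} shows that $F'$ is a.e.\ a multiple of an orthogonal matrix. So $F$ is $1$-quasiconformal on the connected set $X$. Such a map is real analytic: it is conformal for $n=2$, and a M\"obius map for $n\ge3$ by the Liouville theorem of Gehring and Reshetnyak (see \cite{Ri}). As $F$ is the identity on $E$, it is the identity on $X$. \hfill$\Box$

\begin{remark}\label{rem:wave}
{\rm The data entered only through \eqref{eq:data}. This identity also follows from equality of the boundary spectral data $(\mu_k,\varphi_k|_{\partial\Omega})$. By the Laplace transform, it follows as well from equality of the Neumann-to-Dirichlet maps of $\rho\,\partial_t^2u=\nabla\cdot(A\nabla u)$ on $\partial\Omega\times(0,\infty)$. So Theorem \ref{th:main} holds for Gel'fand's problem and for the acoustic wave equation.}
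\end{remark}

\begin{remark}\label{rem:part}
{\rm For an arbitrary smooth $\C_0$, the proof still gives a locally bi-Lipschitz map $F$ satisfying \eqref{eq:push} from an open subset of $X$ onto $X_0\setminus P$, where $P$ is empty or a pocket. In the model of \cite{NW}, with a cavity of any shape, Theorem \ref{th:geo}(c) shows that $X_0\setminus P$ contains the exterior of the closed convex hull of the cavity.}
\end{remark}

The class of competitors in Theorem \ref{th:main} is closed under homogenization, and this yields stability. Recall the compactness theorem of Spagnolo and Murat--Tartar \cite[Chapter 1]{Al}. Every sequence of symmetric matrices $A_k$ satisfying \eqref{eq:ell} has a subsequence that $H$-converges to a symmetric matrix $A$ with the same bounds. For this subsequence, $A_k\nabla v_k\rightharpoonup A\nabla v$ in $L^2$ whenever $v_k\rightharpoonup v$ in $H^1(\Omega)$ and $\nabla\cdot(A_k\nabla v_k)$ is bounded in $L^2(\Omega)$.

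\begin{corollary}\label{cor:stab}
Let $\C_0$ be a smooth conductor without cavity and without pockets. Let $\C_k$ be conductors without cavity that satisfy \eqref{eq:ell} with a common $\kappa$. Suppose that $\Lambda_{\C_k}f\to\Lambda_{\C_0}f$ weakly in $L^2(\partial\Omega\times(0,T))$ for each time-independent $f\in L^2(\partial\Omega)$. Then every subsequence has a further subsequence along which $A_k$ $H$-converges, and $\rho_k$ converges weakly-$*$ in $L^\infty$, to the coefficients of a conductor equivalent to $\C_0$.
\end{corollary}
{\bf Proof.} Choose a subsequence that converges in this sense to a conductor $\C$. The solutions of \eqref{eq:res} for $\C_k$ are bounded in $H^1(\Omega)$. By the property just recalled and Rellich's theorem, they converge weakly to the solution for $\C$. By \eqref{eq:lap}, the boundary temperatures for $\C_k$ on $(0,\infty)$ are bounded by $C(1+t)$, and their Laplace transforms converge weakly to that of the boundary temperature for $\C$. Hence $\Lambda_{\C_k}f\rightharpoonup\Lambda_\C f$. So $\Lambda_\C f=\Lambda_{\C_0}f$, and Theorem \ref{th:main} applies. \hfill$\Box$

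\section{Concluding remarks}\label{con}

We have shown that thermographic data on an arbitrarily short time interval identify a smooth conductor without pockets, including its Robin cavity and impedance, among all uniformly elliptic conductors. The regularity of the competitor is a conclusion: it is smooth in suitable bi-Lipschitz coordinates. In the cavity-free case, Corollary \ref{cor:stab} shows that any scheme which drives the data misfit to zero under pointwise bounds alone recovers the true conductor in the sense of homogenization, up to equivalence.

The theorem does not compare two rough conductors, and we do not know whether it remains true when the smooth conductor has pockets. At the boundary of a pocket only the upper bound for $s_i$ in Step 1 of Lemma \ref{lem:chord} is available, so another idea would be needed there. It would also be of interest to find a rate in Corollary \ref{cor:stab}, and to allow jumps in the coefficients of $\C_0$.

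\end{document}
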